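\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\cantor}{2^\omega}
\newcommand{\lana}{\Sigma^1_1}
\newcommand{\lcoana}{\Pi^1_1}
\newcommand{\hyp}{\Delta^1_1}
\newcommand{\ana}{\mathbf{\Sigma}^1_1}
\newcommand{\coana}{\mathbf{\Pi}^1_1}
\newcommand{\sh}{\mathbf{\Sigma}^1_2}
\newcommand{\E}{\mathrel{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\title{Complexity of essential countability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A $\hyp$ equivalence relation which is Borel reducible to a countable
Borel equivalence relation admits a $\hyp$ reduction of this kind.
Hence essential countability, a $\sh$ property by its definition, is
$\coana$-complete in the codes. This is an analogue, for the universal
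countable Borel equivalence relation, of the
Harrington--Kechris--Louveau theorem that smoothness is effective. It
also follows that essential countability passes to smooth disjoint
unions, and that its failure is always witnessed by Baire category.
\end{abstract}

\maketitle

\section{Introduction}

A Borel equivalence relation is \textit{countable} if all its classes
are countable, and it is \textit{essentially countable} if it is Borel
reducible to a countable one. Equivalently, it is Borel reducible to
the universal countable Borel equivalence relation $E_\infty$
\cite{djk}. Kechris \cite{kechris:sections} proved that Borel actions
of locally compact Polish groups induce essentially countable
relations. Later, essential countability was characterized within
several special classes. This was done by Hjorth and Kechris \cite{hk}
for isomorphism relations, by Hjorth \cite{hjorth} for orbit
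equivalence relations, by Kechris and Louveau \cite{kl} for
hypersmooth relations, by Conley, Lecomte and Miller \cite{clm} for
treeable relations, and by de Rancourt and Miller \cite{drm} for
countable unions of smooth relations. Each of these results assumes
some structure on the relation in advance.

How simple a general characterization can be is a question about
projective complexity. For a fixed Borel equivalence relation $F$, the
codes of Borel equivalence relations Borel reducible to $F$ form a
$\sh$ set. If $F$ is the equality of reals, then this set is $\coana$,
because Harrington, Kechris and Louveau \cite{hkl} showed that a
smooth $\hyp$ equivalence relation has a $\hyp$ reduction to equality.
Such a drop in complexity cannot be expected in general. Adams and
Kechris \cite{ak} proved that Borel reducibility between countable
Borel equivalence relations is $\sh$-complete, and Todor\v{c}evi\'c
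and Vidny\'anszky \cite{tv} proved the same for the existence of a
finite Borel coloring of a Borel graph.

After equality, the two basic targets are $E_0$ and $E_\infty$. For
$E_0$ the question goes back to Dougherty, Jackson and Kechris
\cite{djk}; see \cite{fsv} for recent progress. That case remains
open, and we do not settle it. We answer the corresponding question
for $E_\infty$, for which we know of no earlier solution covering
arbitrary Borel equivalence relations.

\begin{theorem}\label{main}
Every essentially countable $\hyp$ equivalence relation on $\cantor$
has a $\hyp$ reduction to a countable $\hyp$ equivalence relation. The
codes of essentially countable Borel equivalence relations form a
$\coana$-complete set.
\end{theorem}

The proof has two consequences whose statements involve no effective
notions. The first says in particular that a smooth disjoint union of
essentially countable relations is essentially countable. No
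uniformity is assumed of the reductions on the pieces.

\begin{corollary}\label{fibers}
Let $E$ be a Borel equivalence relation on $\cantor$ and let
$p:\cantor\to\cantor$ be a Borel function which takes countably many
values on each $E$-class. If the restriction of $E$ to each fiber of
$p$ is essentially countable, then so is $E$.
\end{corollary}

The second says that Baire category always suffices to prove that a
relation is not essentially countable. For $E_0$ this is false, since
every countable Borel equivalence relation is hyperfinite on a
comeager set \cite{hk}.

\begin{corollary}\label{category}
Let $E$ be a Borel equivalence relation on $\cantor$ which is not
essentially countable. There is a Borel set $\Omega\subseteq\cantor$
with a Polish topology, finer than the inherited one, such that $E$ is
not essentially countable on any comeager Borel subset of $\Omega$. In
particular, $E$ has no universally Baire measurable reduction to a
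countable Borel equivalence relation.
\end{corollary}

\section{Notation}

We write $X$ for $\cantor$ and identify $X$ recursively with
$\omega\times X$, $X\times X$ and $X\times X^\omega$ when convenient.
For a function $g$ on $X$ we put $\ker g=\{(x,y):g(x)=g(y)\}$. An
equivalence relation is \textit{smooth} if it is $\ker g$ for a Borel
$g:X\to X$, and \textit{$\sigma$-smooth} if it is a countable union of
smooth equivalence relations. A function $f$ on $X$ is
\textit{universally Baire measurable} if $f\circ j$ is Baire
measurable for every continuous map $j$ from a Polish space to $X$.

Borel sets are coded in the usual way by well-founded labelled trees.
The set of codes is $\coana$, and the set coded by $c$ is $\hyp(c)$,
uniformly in $c$. We state effective results without parameters, and
all of them relativize.

We use the following facts, for which see \cite{moschovakis} and
\cite{gao}. The $\hyp$ subsets of $X$, and likewise the $\hyp$
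functions from $X$ to $X$, are indexed by a $\lcoana$ set of integers,
and on this set membership and evaluation have both $\lana$ and
$\lcoana$ definitions. The relation $y\in\hyp(x)$ is $\lcoana$, and
$\lcoana$ is closed under the quantifier $\exists y\in\hyp(x)$. Every
member of a countable $\lana(x)$ set is $\hyp(x)$. Every $\lcoana$
subset of $X^n\times\omega$ has a $\lcoana$ uniformization. We also
need three standard principles.

\begin{itemize}
\item \textit{Boundedness.} Let $A\subseteq X^n$ be $\lana$, let
$Q\subseteq\omega$ and $P\subseteq X^n\times Q$ be $\lcoana$, and
suppose that $\forall a\in A\ \exists k\ P(a,k)$. Then there is a
$\hyp$ set $K\subseteq Q$ such that
$\forall a\in A\ \exists k\in K\ P(a,k)$. (Uniformize $P$ and separate
the image of $A$, which is $\lana$, from $\omega\setminus Q$.)
\item \textit{Reflection.} If a property of subsets of $X^n$ is
$\lcoana$ on $\lana$, then every $\lana$ set with the property is
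contained in a $\hyp$ set with the property.
\item \textit{Invariant separation} \cite{hkl}. Two disjoint $\lana$
sets which are invariant under a $\lana$ equivalence relation are
separated by an invariant $\hyp$ set.
\end{itemize}

The \textit{Gandy--Harrington topology} on $X^n$ is generated by the
$\lana$ subsets of $X^n$. From now on the words meager, comeager and
Baire property refer to this topology, while Borel and analytic refer
to the usual one. The Gandy--Harrington topology is finer than the
usual one, and no nonempty $\lana$ set is meager. The set
$\Omega=\{x\in X:\omega_1^x=\omega_1^{CK}\}$ is open and dense in it,
and is a Polish subspace (see \cite{gao}). In every topological space
the sets with the Baire property are closed under the Souslin
operation \cite[Section 29]{kechris:classical}. So all members of
$\sigma(\ana)$, the $\sigma$-algebra generated by the analytic sets,
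have the Baire property.

If $A$ is $\lana$, then we say that a statement holds \textit{for
generic $a\in A$} if it fails only on a meager subset of $A$. We will
often use the following form of the Baire category theorem. If $A$ is
a nonempty $\lana$ set and countably many sets with the Baire property
cover a comeager part of $A$, then one of them is comeager in a
nonempty $\lana$ subset of $A$.

\section{Covering}

Throughout this section and the next one, $E$ is a $\hyp$ equivalence
relation on $X$.

\begin{definition}
A function $g:X\to X$ is \textit{fine} (for $E$) if $\ker g\subseteq E$.
\end{definition}

Our first step is to replace a Borel covering of $E$ by smooth
relations with an effective one. The Borel covering is needed only on
a comeager set.

\begin{proposition}\label{covering}
Let $G\subseteq X$ be a comeager Borel set and let $\varphi_n:X\to X$,
$n<\omega$, be Borel functions such that
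$$E\cap G^2=\bigcup_{n<\omega}(\ker\varphi_n\cap G^2).$$
Then for every $(x,y)\in E$ there is a fine $\hyp$ function $g$ with
$g(x)=g(y)$.
\end{proposition}

The argument builds on the analysis of invariant $\hyp$ sets in
\cite{hkl}. The relevance of $\sigma$-smoothness to essential
countability was shown in \cite{drm}. We start with a standard remark
on projections.

\begin{lemma}\label{projection}
Let $\pi:X^n\to X^m$ be a projection onto some of the coordinates, let
$A\subseteq X^n$ be $\lana$ and let $Z\subseteq X^m$ have the Baire
property. Then $Z$ is comeager in $\pi[A]$ if and only if $\pi(a)\in Z$
for generic $a\in A$.
\end{lemma}

\begin{proof}
Images and preimages of $\lana$ sets under $\pi$ are $\lana$. So $\pi$
is continuous and open for the Gandy--Harrington topologies, and
preimages of meager sets are meager. This gives the implication from
left to right.

If $Z$ is not comeager in $\pi[A]$, then there is a nonempty $\lana$
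set $W\subseteq\pi[A]$ with $Z\cap W$ meager. The set
$A\cap\pi^{-1}[W]$ is $\lana$ and nonempty, and $\pi(a)\notin Z$ for
generic $a$ in it. Hence the right-hand side fails.
\end{proof}

Given $R\subseteq X^2$, call $D\subseteq X$ \textit{$R$-invariant} if
$x\in D\Leftrightarrow y\in D$ for all $(x,y)\in R$. Put
$$R^*=\{(x,y)\in X^2:\ x\in D\Leftrightarrow y\in D
\text{ for every $R$-invariant $\hyp$ set }D\}.$$
If $R$ is $\lana$, then the indices of $R$-invariant $\hyp$ sets form
a $\lcoana$ set, and therefore $R^*$ is $\lana$.

\begin{lemma}\label{descent}
Let $R\subseteq X^2$ be $\lana$ and let $\varphi:X\to X$ be Borel. If
$\varphi(x)=\varphi(y)$ for generic $(x,y)\in R$, then
$\varphi(x)=\varphi(y)$ for generic $(x,y)\in R^*$.
\end{lemma}

\begin{proof}
Replacing $R$ with $R\cup R^{-1}$ changes neither the hypothesis nor
$R^*$, so assume that $R$ is symmetric. Fix $m<\omega$ and write
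$\chi(x)=\varphi(x)(m)$. It suffices to prove that $\chi(x)=\chi(y)$
for generic $(x,y)\in R^*$.

For $i\in2$ call a $\lana$ set $W\subseteq X$ an \textit{$i$-set} if
$\chi(x)=i$ for generic $x\in W$. Let $W$ be an $i$-set and put
$A=R\cap(W\times X)$. For generic $(x,y)\in A$ we have $\chi(x)=i$ by
Lemma \ref{projection}, and $\chi(x)=\chi(y)$ by the hypothesis.
Lemma \ref{projection}, applied to the second coordinate, shows that
$$R[W]=\{y:\exists x\in W\ (x,y)\in R\}$$
is an $i$-set. Hence so is the $\lana$ set
$$[W]=W\cup R[W]\cup R[R[W]]\cup\dots,$$
which is the saturation of $W$ under the $\lana$ equivalence relation
generated by $R$.

Let $W_0$ be a $0$-set and $W_1$ be a $1$-set. The set
$[W_0]\cap[W_1]$ is $\lana$ and meager, so it is empty. By invariant
separation, some $R$-invariant $\hyp$ set contains $W_0$ and misses
$W_1$. Therefore
\begin{equation}\label{apart}
R^*\cap(W_0\times W_1)=R^*\cap(W_1\times W_0)=\emptyset.\tag{$*$}
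\end{equation}

Let $Z$ be the set of those $x$ which belong to some $\chi(x)$-set.
Every nonempty $\lana$ set contains a nonempty $0$-set or a nonempty
$1$-set, and there are only countably many $\lana$ sets. So $Z$ is
comeager. By Lemma \ref{projection}, both coordinates of a generic
$(x,y)\in R^*$ lie in $Z$, and for such a pair \eqref{apart} gives
$\chi(x)=\chi(y)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{covering}]
The indices of fine $\hyp$ functions form a $\lcoana$ set. Hence
$$R_0=\{(x,y)\in E:\ g(x)\neq g(y)\text{ for every fine $\hyp$ function }g\}$$
is $\lana$. Suppose that it is nonempty. A generic pair in $R_0$ lies
in $G^2$, and so in one of the sets $\ker\varphi_n$. Pick $n$ and a
nonempty $\lana$ set $R\subseteq R_0$ such that
$\varphi_n(x)=\varphi_n(y)$ for generic $(x,y)\in R$.

By Lemmas \ref{projection} and \ref{descent}, a generic pair in $R^*$
lies in $\ker\varphi_n\cap G^2$, which is contained in $E$. So the
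$\lana$ set $R^*\setminus E$ is meager, and hence empty. This means
that every pair in $X^2\setminus E$ is separated by an $R$-invariant
$\hyp$ set.

Write $D_k$ for the $\hyp$ set with index $k$. By boundedness there is
a $\hyp$ set $K$ of indices of $R$-invariant sets such that every pair
in $X^2\setminus E$ is separated by some $D_k$ with $k\in K$. Define
$g:X\to X$ by
$$g(x)(k)=1\quad\text{iff}\quad k\in K\text{ and }x\in D_k.$$
Then $g$ is $\hyp$ and $R\subseteq\ker g\subseteq E$. This contradicts
$\emptyset\neq R\subseteq R_0$.
\end{proof}

There are only countably many $\hyp$ functions, so the conclusion of
Proposition \ref{covering} implies that $E$ is $\sigma$-smooth. Taking
$G=X$, we see that it is equivalent to $\sigma$-smoothness. Thus
$\sigma$-smoothness is also $\coana$ in the codes.

\section{Effectiveness}

Proposition \ref{covering} supplies, for each pair of equivalent
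points, a real which is hyperarithmetic in both of them and determines
their class. We now find one such real for all points of a class at
once.

\begin{theorem}\label{effective}
The following are equivalent for a $\hyp$ equivalence relation $E$ on
$X$.
\begin{itemize}
\item[(i)] $E$ is essentially countable.
\item[(ii)] The restriction of $E$ to some comeager Borel set is
essentially countable.
\item[(iii)] For every $y\in X$ there is a fine $\hyp$ function $g$
such that $g(y)\in\hyp(x)$ for all $x\E y$.
\item[(iv)] There is a fine $\hyp$ function $h$ such that
$h(y)\in\hyp(x)$ whenever $x\E y$.
\item[(v)] There is a $\hyp$ reduction of $E$ to a countable $\hyp$
equivalence relation on $X$.
\end{itemize}
\end{theorem}

The passage from (iv) to (v) is the effective form of a lemma of
Kechris \cite{kechris:sections}. We include the proof.

\begin{lemma}\label{quotient}
Let $h$ be a fine $\hyp$ function which takes countably many values on
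each $E$-class. Then $h$ is a reduction of $E$ to a countable $\hyp$
equivalence relation on $X$.
\end{lemma}

\begin{proof}
Consider the $\lana$ sets
\begin{align*}
S&=\{(h(x),h(y)):(x,y)\in E\}\cup\{(u,u):u\in X\},\\
N&=\{(h(x),h(y)):(x,y)\notin E\}.
\end{align*}
Since $h$ is fine, $S$ is an equivalence relation disjoint from $N$.
The $S$-class of a point $u$ is countable and $\lana(u)$, so it is
contained in $\hyp(u)$.

For $Q\subseteq X^2$ call $u_0,\dots,u_k$ a \textit{$Q$-chain} if all
consecutive pairs belong to $Q\cup Q^{-1}$. The property
$$\text{for every $Q$-chain }u_0,\dots,u_k\text{ we have }
(u_0,u_k)\notin N\text{ and }u_k\in\hyp(u_0)$$
is $\lcoana$ on $\lana$, and it holds for $Q=S$. By reflection it
holds for some $\hyp$ set $Q\supseteq S$. Let $F$ be the equivalence
relation generated by $Q$. It is $\lana$ and has countable classes.
Every $Q$-chain starting at $u$ is $\hyp(u)$, so the quantifier over
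chains in the definition of $F$ can be restricted to $\hyp(u)$. Hence
$F$ is also $\lcoana$. Finally, $S\subseteq F$ and $F\cap N=\emptyset$
say that $h$ reduces $E$ to $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{effective}]
The implications (v)$\Rightarrow$(i)$\Rightarrow$(ii) are trivial, and
(iv)$\Rightarrow$(v) follows from Lemma \ref{quotient}.

(iii)$\Rightarrow$(iv). Write $g_k$ for the $\hyp$ function with index
$k$. The relation
$$k\text{ is an index},\quad g_k\text{ is fine},\quad
\forall x\ \big(x\E y\Rightarrow g_k(y)\in\hyp(x)\big)$$
is $\lcoana$ in $(y,k)$, and for every $y$ it holds for some $k$. Let
$y\mapsto k(y)$ be a $\lcoana$ uniformization. Being total, it is
$\hyp$. The function $h(y)=(k(y),g_{k(y)}(y))$ witnesses (iv).

(ii)$\Rightarrow$(iii). Let $G$ be a comeager Borel set, let $F$ be a
countable Borel equivalence relation on $X$, and let $f:X\to X$ be a
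Borel function whose restriction to $G$ reduces $E\cap G^2$ to $F$. By
the Feldman--Moore theorem \cite{fm}, $F$ is the union of the graphs
of Borel involutions $\iota_n$, $n<\omega$. We may assume that
$\iota_0$ is the identity. Let $\varphi_n(x)$ be the lexicographically
smaller of $f(x)$ and $\iota_n(f(x))$. Then $\varphi_n(x)=\varphi_n(y)$
if and only if $f(y)\in\{f(x),\iota_n(f(x))\}$. So the hypothesis of
Proposition \ref{covering} holds.

By the Jankov--von Neumann theorem \cite[Theorem 18.1]{kechris:classical}
there is a $\sigma(\ana)$-measurable function $t:X\to X$ such that
$t(u)\in G$ and $f(t(u))=u$ for all $u\in f[G]$. Put
$$s_n=t\circ\iota_n\circ f.$$
These functions are $\sigma(\ana)$-measurable and have two properties:
\begin{itemize}
\item[(a)] if $y\in G$, then $s_0(y)\E y$;
\item[(b)] if $x,y\in G$ and $x\E y$, then $s_0(y)=s_n(x)$ for some $n$.
\end{itemize}

Let $Y$ be the set of those $y$ for which (iii) fails. By the
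computation in the proof of (iii)$\Rightarrow$(iv), it is $\lana$.
Suppose that it is nonempty. By (a) and Proposition \ref{covering},
the countably many sets
$$\{y\in X:g(y)=g(s_0(y))\},\qquad g\text{ a fine $\hyp$ function},$$
cover $G$. They have the Baire property. So there are a fine $\hyp$
function $g$ and a nonempty $\lana$ set $U\subseteq Y$ such that
\begin{equation}\label{selector}
g(y)=g(s_0(y))\quad\text{for generic }y\in U.\tag{$**$}
\end{equation}
Since $U\subseteq Y$, the $\lana$ set
$$B=\{(x,y)\in E:\ y\in U\text{ and }g(y)\notin\hyp(x)\}$$
is nonempty. By Lemma \ref{projection}, a generic $(x,y)\in B$ has both
coordinates in $G$ and satisfies the equation in \eqref{selector}. By
(b), it then satisfies $g(y)=g(s_n(x))$ for some $n$. For each $n$ the
last equation defines a set in $\sigma(\ana)$. So we can fix $n$ and a
nonempty $\lana$ set $B'\subseteq B$ such that
$$g(y)=g(s_n(x))\quad\text{for generic }(x,y)\in B'.$$

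Consider now the $\lana$ set
$$T=\{(x,y,y')\in X^3:\ (x,y)\in B',\ (x,y')\in B',\ g(y)\neq g(y')\}.$$
Apply Lemma \ref{projection} to the projections onto $(x,y)$ and onto
$(x,y')$. It follows that a generic triple in $T$ satisfies
$g(y)=g(s_n(x))=g(y')$. No triple in $T$ does, so $T$ is meager, and
hence empty.

Take any $(x,y)\in B'$. As $T$ is empty, the $\lana(x)$ set
$\{g(y'):(x,y')\in B'\}$ has $g(y)$ as its only element. Thus
$g(y)\in\hyp(x)$, contrary to $(x,y)\in B$. We conclude that $Y$ is
empty.
\end{proof}

\section{Complexity}

It remains to derive the statements made in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion is the implication (i)$\Rightarrow$(v) of Theorem
\ref{effective}.

The set of those $c$ which code a Borel equivalence relation $E_c$ on
$X$ is $\coana$. By Theorem \ref{effective} relativized to $c$, the
relation $E_c$ is essentially countable if and only if some integer is
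an index of a $\hyp(c)$ function $h:X\to X$ such that for all $x,y\in X$
$$\big(h(x)=h(y)\Rightarrow x\mathrel{E_c}y\big)\quad\text{and}\quad
\big(x\mathrel{E_c}y\Rightarrow h(y)\in\hyp(c,x)\big).$$
This is a $\coana$ condition on $c$.

For the lower bound we use the relation $E_1$ of eventual equality on
$X^\omega$, which is not essentially countable (see \cite{kl}).
Identify $\omega^\omega$ with the set of those elements of $X$ which
take the value $1$ infinitely often. For a tree $T$ on $\omega$ let
$[T]\subseteq X$ be the set of its infinite branches. Declare $(a,b)$
and $(a',b')$ in $X\times X^\omega$ to be $E_T$-equivalent if
$$a=a'\quad\text{and}\quad
\big(b=b'\ \text{ or }\ (a\in[T]\text{ and }b\mathrel{E_1}b')\big).$$
The definition is arithmetical in $T$, so a Borel code for $E_T$ can be
chosen continuously in $T$. If $T$ is well-founded, then $E_T$ is the
equality relation. Otherwise $E_1$ reduces to $E_T$. Hence the
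$\coana$-complete set of well-founded trees reduces continuously to the
set in question.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fibers}]
Let $E$ and $p$ be $\hyp(c)$. For $u\in X$ let $E^u$ be the equivalence
relation which agrees with $E$ on $p^{-1}(u)$ and whose other classes
are singletons. It is essentially countable and $\hyp(c,u)$, uniformly
in $u$. By Theorem \ref{effective}, there is an index $k$ of a
$\hyp(c,u)$ function which witnesses (iv) for $E^u$ relative to
$(c,u)$. This is a $\lcoana(c)$ condition on $(u,k)$, so we can choose
$k$ as a $\hyp(c)$ function of $u$. Let $h_u$ be the function with the
chosen index and put
$$h(x)=\big(p(x),h_{p(x)}(x)\big).$$
Then $h$ is $\hyp(c)$ and fine for $E$. An $E$-class meets countably
many fibers of $p$, and $h$ takes countably many values on its
intersection with each fiber. Lemma \ref{quotient}, relativized to
$c$, shows that $E$ is essentially countable.
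\end{proof}

\begin{proof}[Proof of Corollary \ref{category}]
Relativizing if necessary, assume that $E$ is $\hyp$. Let $\Omega$ be
the set from Section 2, with the Gandy--Harrington topology. Its
inclusion into $X$ is a continuous injection of a Polish space. So, by
the Lusin--Souslin theorem, $\Omega$ is Borel in $X$ and the two
topologies on it have the same Borel sets. Since $\Omega$ is open and
dense in the Gandy--Harrington topology, a comeager subset of $\Omega$
is comeager in $X$. The first assertion is now the implication
(ii)$\Rightarrow$(i) of Theorem \ref{effective}.

A universally Baire measurable reduction of $E$ to a countable Borel
equivalence relation would be Baire measurable on $\Omega$. It would
then be continuous, and so Borel, on a dense $G_\delta$ subset of
$\Omega$, which contradicts the first assertion.
\end{proof}

\end{document}
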